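\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title[Jet differentials and the Shafarevich problem]{Jet differentials and the number of families of curves with prescribed degeneracy locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of non-isotrivial families of curves of genus $g\ge2$ over a curve of genus $q$ with $s$ punctures, counted up to twist, is $e^{o(q+s)}$ when $g$ and the gonality of the base are bounded. We also show that the number of holomorphic Lefschetz fibrations of genus $g$ over $\PP^1$ with $s$ given critical values is at most polynomial in $s$. The main tool is a construction of logarithmic jet differentials whose poles at the punctures are much smaller than expected.
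\end{abstract}
\maketitle

\section{Introduction}

Let $B$ be a smooth projective complex curve of genus $q$, let $S\subset B$ be a set of $s$ points, and let $g\ge2$. The theorem of Parshin \cite{Par} and Arakelov \cite{Ar}, conjectured by Shafarevich, states that there are only finitely many non-isotrivial smooth projective families of curves of genus $g$ over $B\setminus S$. It expresses two hyperbolicity properties of the moduli space: maps into it have bounded degree, and they are rigid.

The problem of estimating the number of such families is much less understood. Caporaso \cite{Cap} proved that there is a bound depending only on $(g,q,s)$, and Heier \cite{Hei} gave an explicit one, which grows faster than exponentially in $s$. These results count the components of a parameter space whose dimension grows with $s$. To our knowledge no subexponential bound was known, even for $B=\PP^1$. The purpose of this paper is to prove one.

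Denote by $\mathcal F_g(B,S)$ the set of non-constant maps $B\setminus S\to M_g$ induced by smooth projective families. Thus we identify two families when they are \emph{twists} of each other, i.e.\ when their generic fibers are isomorphic over $\overline{\CC(B)}$. This is necessary, since a hyperelliptic family has at least $2^{s-1}$ quadratic twists. It has no effect when the geometric generic fiber has no automorphisms.

\begin{theorem}[See Theorem \ref{subexp}]\label{A}
For all $g\ge2$, $m\ge1$ and $\epsilon>0$ there is a constant $C$ such that
$$\#\mathcal F_g(B,S)\le Ce^{\epsilon(q+s)}$$
whenever $B$ has gonality at most $m$.
\end{theorem}

When the singular fibers have bounded complexity, we get much more.

\begin{theorem}[See Theorem \ref{poly}]\label{B}
For all $g\ge2$, $q\ge0$ and $k\ge1$ there is a constant $C$ with the following property. At most $(s+2)^C$ elements of $\mathcal F_g(B,S)$ come from relatively minimal semistable fibrations whose singular fibers lie exactly over $S$ and have at most $k$ nodes each.
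\end{theorem}

Two stable curves over $\PP^1$ with the same moduli map are isomorphic, because their scheme of isomorphisms is finite and unramified over the base. Hence we have the following statement: \emph{up to isomorphism over $\PP^1$, there are at most $(s+2)^{C(g)}$ relatively minimal holomorphic Lefschetz fibrations of genus $g$ with a given set of $s\geq1$ critical values.}

\medskip
\noindent{\bf Remark}: The constants do not depend on the position of $S$ or on the moduli of $B$. Our proof does not compute them. We do not remove the dependence on the gonality, and we do not know whether $\#\mathcal F_g(\PP^1,S)$ itself is polynomially bounded.
\medskip

The idea is to show that the moduli maps of large degree satisfy a common system of ordinary differential equations of bounded order and degree. We combine three ideas from earlier work.
\begin{itemize}
\item Demailly \cite{Dem} produced negatively twisted jet differentials by observing that the graded pieces of a jet bundle are, on average, powers of the canonical bundle. See \cite{Cad} for an algebraic proof and \cite{GHX} for a recent application to the Second Main Theorem.
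\item Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} introduced interpolation with ``hidden derivatives'' for the list decoding of Reed--Solomon codes (see also \cite{Jer}). We adapt it to reduce the poles of jet differentials along $S$.
\item When a jet differential vanishes on the variety of jets under consideration, one can use its first nonzero normal coefficient, as Qin and Tian do in \cite{QT}. We estimate the rank of all these coefficients at once.
\end{itemize}

\section{Families of curves and equivariant maps}

\subsection{Positivity of the logarithmic cotangent bundle}

Fix $g\ge2$ and $m\ge1$. Throughout the paper, $C$ and $c$ are positive constants which never depend on $S$ or on the maps being counted.

Let $\mathcal M$ be the moduli space of curves of genus $g$ with symplectic level $3$ structure. Put
$$U=\mathcal M^m,\qquad n=\dim U,\qquad G=\mathrm{Sp}_{2g}(\mathbb Z/3)^m\rtimes\mathfrak S_m .$$
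The normalization of $\overline M_g$ in $\mathcal M$ carries a stable curve extending the universal curve \cite{Del}. Take an equivariant log resolution of its $m$-th power, and then blow up the boundary strata in order of increasing dimension. We get a smooth projective $G$-variety $X\supset U$ with the following properties. The boundary $D=X\setminus U$ has simple normal crossings, the $m$ universal curves extend to stable curves over $X$, and an element of $G$ fixing a point preserves each component of $D$ through that point.

Write $\Omega=\Omega^1_X(\log D)$. Let $\varpi:X\to X/G\subset\PP^N$ be the quotient map and let $A=\varpi^*\mathcal O(1)$. For a map $\varphi:Y\to X$ from a smooth projective curve, let $\kappa_i(\varphi)$ be the self-intersection of the relative dualizing sheaf of the $i$-th stable curve over $Y$. The next lemma is of a standard type (see \cite{EV}).

\begin{lemma}\label{pos}
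Suppose that $\varphi(Y)$ meets $U$ and that the $m$ components of $\varphi$ are non-constant. Then all $\kappa_i(\varphi)$ are positive, and
$$\mu_{\min}(\varphi^*\Omega)\ge\frac{\min_i\kappa_i(\varphi)}{4g(g-1)},\qquad \deg\varphi^*A\le C\sum_i\kappa_i(\varphi).$$
\end{lemma}

\begin{proof}
The class $\sum\kappa_i$ is the pull-back of an ample class on $\overline M_g^{\,m}$ by a map which is finite over $M_g^m$. So a multiple of it minus $A$ is globally generated on $U$. This gives the second inequality. The ampleness of $\kappa$ on $\overline M_g$ also gives $\kappa_i(\varphi)>0$.

Let $f$ be the minimal regular model of the $i$-th family, with relative canonical class $\omega$ and fiber $F$, and put $\tau=\omega^2/(4g(g-1))$. For a section $\sigma$, the Hodge index theorem gives $((2g-2)\sigma-\omega)^2\le0$, i.e.\ $\omega\cdot\sigma\ge\tau$. Applying this after base change, we see that $\omega-\tau F$ is nef, and it is big since its square is positive. The Kawamata--Viehweg vanishing theorem and Serre duality then give $\mathrm{Hom}(f_*\omega^{\otimes2},N)=0$ for every line bundle $N$ of degree less than $\tau$. The same holds after every finite base change, so $\mu_{\min}(f_*\omega^{\otimes2})\ge\tau$. Finally, the Kodaira--Spencer map from the sum of these $m$ bundles to $\varphi^*\Omega$ is generically an isomorphism.
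\end{proof}

In Sections 2 to 5, $S$ denotes a set of $s$ points of $\CC\subset\PP^1$, and $\partial=d/dt$.

\begin{definition}
An \emph{$S$-curve} consists of a connected Galois cover $t:Y\to\PP^1$, unramified outside $S$, whose group is a subgroup $H$ of $G$, together with an $H$-equivariant map $\varphi:Y\to X$ such that $\varphi^{-1}(D)\subset t^{-1}(S)$ and $\kappa_1(\varphi)=\dots=\kappa_m(\varphi)>0$. It induces a map $\psi:\PP^1\to\PP^N$, whose degree $d$ is called the \emph{degree} of the $S$-curve.
\end{definition}

We count $S$-curves by their maps $\psi$, and we fix one $\varphi$ for each $\psi$. From now on, degrees and slopes on $Y$ are divided by $\deg t$. The differential $\varphi^*\Omega\to t^*K_{\PP^1}(S)$ is nonzero, so Lemma \ref{pos} gives
\begin{equation}\label{slopes}
cd\le\mu_{\min}(\varphi^*\Omega)\le s-2,\qquad \deg\varphi^*\Omega\le Cd,\qquad\deg\varphi^*D\le Cd.
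\end{equation}

\subsection{Local types}

A \emph{chart} is an affine open subset of $X$ with \'etale coordinates $x_1,\dots,x_n$ in which $D=(x_1\cdots x_l=0)$. We put $\xi_i=\log x_i$ for $i\le l$ and $\xi_i=x_i$ for $i>l$. Fix finitely many charts such that the fixed locus of each $\gamma\in G$ is covered by charts whose coordinates are eigenfunctions of $\gamma$.

Let $\varphi$ be an $S$-curve, let $P\in Y$ lie over $\alpha\in S$, and put $T=t-\alpha$. Choose a chart at $\varphi(P)$ adapted in this way to a generator of the inertia group of $P$. Then
$$x_i\circ\varphi=T^{\rho_i}g_i(T),\qquad g_i\in\CC[[T]],\quad \rho_i\in|G|^{-1}\mathbb Z_{\ge0},$$
where $g_i$ is a unit for $i\le l$, and $\rho_i<1$ for $i>l$. We call the chart together with $(\rho_i)$ the \emph{type} of $\varphi$ at $P$. The \emph{contact order} $c_\alpha=\sum_{i\le l}\rho_i$ depends only on $\alpha$, and $\sum_\alpha c_\alpha=\deg\varphi^*D$.

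To a type at $\alpha$ we attach new jet coordinates, for $j\ge1$:
$$u_{ij}=\partial^j(\xi_i-\rho_i\log T)\quad(i\le l),\qquad u_{ij}=T^{\rho_i}\partial^j(T^{-\rho_i}x_i)\quad(i>l).$$
\emph{The functions $u_{ij}(\varphi)$ are regular at $P$.} Put $u_{i0}=1$ for $i\le l$ and $u_{i0}=x_i$ for $i>l$. By the Leibniz rule there are constants $c_{ijk}$, depending only on the type, such that
\begin{equation}\label{subst}
\partial^j\xi_i=u_{ij}+\sum_{k=1}^jc_{ijk}T^{-k}u_{i,j-k}.
\end{equation}
At a point $P$ which does not lie over $S$, including the points over $\infty$, we take any chart at $\varphi(P)$ and set $u_{ij}=\partial^j\xi_i$. These functions are again regular at $P$.

\section{Rigidity and two counting results}

Choose sections $\omega_1,\omega_2,\dots$ generating $\Omega\otimes A^b$ for some $b$. Let $\sigma$ run through the coefficients of the polynomials $\prod_{\gamma\in G}(\lambda-\gamma^*\omega_i)$. Each $\sigma$ is a $G$-invariant section of $\Sym^a\Omega\otimes A^{ab}$ for some $a=a(\sigma)$.

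Partition $\varpi(U)$ into finitely many smooth pieces $\Sigma$, each closed in the complement of a hypersurface $(R=0)$, such that $\varpi^{-1}(\Sigma)_{\rm red}\to\Sigma$ is \'etale. The $\sigma$ descend to $\Sigma$. After replacing $R$ by a power, we can write them there as $R_\sigma(z,dz)/R(z)$, with $R_\sigma$ polynomial.

For a finite set $S'\subset\CC$, let $\mathcal W(\Sigma,S',d)$ be the set of tuples $p=(p_0,\dots,p_N)$ of polynomials of degree at most $d$ with the following properties. They define a map $\psi_p$ of degree $d$ whose generic point lies in $\Sigma$, and for each $\sigma$ there is a polynomial $f_\sigma$ with
\begin{equation}\label{reg}
R_\sigma(p,p')\prod_{\alpha\in S'}(t-\alpha)^a=f_\sigma R(p),\qquad\deg f_\sigma\le a(\#S'-2+bd).
\end{equation}
This says that $\psi_p^*\sigma$ is a regular section of $(K_{\PP^1}(S')\otimes\mathcal O(bd))^a$. An $S$-curve of degree $d$ is represented in some $\mathcal W(\Sigma,S,d)$. It is also represented in $\mathcal W(\Sigma,S',d)$ for $S'=S\cap(R(p)=0)$, and $\#S'\le Cd$.

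\begin{lemma}\label{rigid}
Let $\zeta\mapsto p(\zeta)$ be a morphism from an irreducible variety into $\mathcal W(\Sigma,S',d)$. If some $p(\zeta_0)$ represents an $S$-curve, then $\psi_{p(\zeta)}$ is independent of $\zeta$.
\end{lemma}

\begin{proof}
Near $\zeta_0$, the $m$ components of the local lifts of $\psi_{p(\zeta)}$ to $X$ are non-constant. Take any holomorphic disc near $\zeta_0$, with parameter $u$. Near a general value of $u$, the normalized pull-backs of $\varpi$ give a smooth family of maps $\varphi_u:Y_u\to X$ whose branch points move holomorphically without meeting.

By (\ref{reg}), outside $S'$ the quotient of $\varphi_u^*\omega_i$ by the differential of a local coordinate on $\PP^1$ is integral, hence regular. So, outside $S'$, the map $\varphi_u$ avoids $D$ and its derivative with respect to that coordinate is regular.

Let $v$ be the derivative of $\varphi_u$ in $u$ with $t$ fixed. Near a point of $Y_u$ write $t=t_0(u)+\tau^e$, using $1/t$ at infinity. Then
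$$v=\frac{\partial\varphi_u}{\partial u}\Big|_\tau-t_0'(u)\frac{d\varphi_u}{dt}.$$
The first term is a regular logarithmic vector field. The second is zero over $S'$ and regular elsewhere. Hence $v\in H^0(Y_u,\varphi_u^*\Omega^\vee)$, which is zero by Lemma \ref{pos}. Thus $\psi_{p(\zeta)}$ is constant near $\zeta_0$, and therefore everywhere.
\end{proof}

We use B\'ezout's inequality in the following form: a subset of $\CC^h$ defined by polynomials of degree at most $\delta$ has at most $\delta^h$ irreducible components.

\begin{proposition}\label{small}
There are at most $C^d\sum_{k\le Cd}\binom sk$ $S$-curves of degree $d$.
\end{proposition}

\begin{proof}
Choose $\Sigma$ and $S'\subset S$ with $\#S'\le Cd$. The condition $\psi_p(\PP^1)\subset\overline\Sigma$ and the identities (\ref{reg}) are equations of bounded degree in the $O(d)$ coefficients of $p$ and the $f_\sigma$. The other conditions defining $\mathcal W(\Sigma,S',d)$ are open. By Lemma \ref{rigid}, each irreducible component accounts for at most one $S$-curve.
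\end{proof}

Cover $U$ by finitely many affine open sets, each having \'etale coordinates and avoiding a coordinate hyperplane of $\PP^N$. It suffices to count the $S$-curves whose generic point lies in one of them, say $U_0$. We fix $U_0$, its coordinates $y_1,\dots,y_n$, and generators of $\CC[U_0]$. We assume $z_0\ne0$ on $U_0$, and we include $U_0$ among our charts. The coordinate ring of the jet space $J_rU_0$ is
$$\mathcal O_r=\CC[U_0][y_i^{(j)}:1\le i\le n,\ 1\le j\le r].$$

\begin{proposition}\label{ode}
Let $\Delta,a_1,\dots,a_n\in\CC(t)\otimes\mathcal O_r$ have degree at most $\delta$ in the generators of $\mathcal O_r$. Then at most $s^{C(r,\delta)}$ $S$-curves satisfy $\Delta\neq0$ and $\Delta y_i^{(r+1)}=a_i$ for all $i$.
\end{proposition}

\begin{proof}
Fix $d\le Cs$ and $\Sigma$. There are finitely many such $S$-curves. Choose a general $t_0\in\CC$ and a branch of each of them at $t_0$. Let $\zeta\in\CC^h$ be the value at $t_0$ of $1/\Delta$ and of the generators of $\mathcal O_r$; here $h$ depends only on $r$. By the differential equations, the $k$-th Taylor coefficient of $\psi_i=(z_i/z_0)\circ\psi$ is a polynomial in $\zeta$ of degree $O(k+1)$, the same for all the curves.

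Up to a scalar, $p$ is the only solution of degree at most $d$ of the linear system $p_i\equiv\psi_ip_0$ modulo $(t-t_0)^{2d+1}$. Apply Cramer's rule to general linear combinations of these equations. We get a polynomial map $\zeta\mapsto p(\zeta)$ of degree $O(d^2)$ which represents each of our curves.

When $R(p)\ne0$, the existence of $f_\sigma$ in (\ref{reg}) is the vanishing of minors of size $O(s)$. So the preimage of $\mathcal W(\Sigma,S,d)$ is open in a subset of $\CC^h$ defined by equations of degree $O(s^3)$. We conclude by B\'ezout's inequality and Lemma \ref{rigid}.
\end{proof}

\section{Jet differentials with small poles}

\subsection{Counting monomials}

For an exponent $a=(a_{ij})_{1\le i\le n,\,j\ge1}$ put $\wt a=\sum ja_{ij}$, $|a|_i=\sum_ja_{ij}$ and $|a|=\sum_i|a|_i$. Let $P_n(W)$ be the number of exponents of weight at most $W$. The asymptotic formula for colored partitions (\cite{And}, Theorem 6.2) gives
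\begin{equation}\label{part}
P_n(W)\sim c\,W^{-(n+1)/4}\exp\big(\pi\sqrt{2nW/3}\big).
\end{equation}
For a large integer $W$ we set
$$w=\sqrt{6W/(n\pi^2)},\quad z=e^{-1/w},\quad\beta=\lceil w\log w\rceil,\quad\Phi=\prod_{j\ge1}(1-z^j)^{-1}.$$
Since $\log\Phi\le\pi^2w/6$, we have
\begin{equation}\label{saddle}
z^{-W}\Phi^n\le W^{C}P_n(W).
\end{equation}

\begin{lemma}\label{prob}
Let $a$ be uniformly distributed among the exponents of weight at most $W$. Then $\Prob(\wt a\le W-x)\le Cz^x$ for $x\ge0$. Moreover, as $W\to\infty$,
$$\EE a_{ij}\le Cw,\qquad \EE|a|^p\le C_p\beta^p,\qquad\EE\big||a|_i-\beta\big|=o(\beta).$$
\end{lemma}

\begin{proof}
The logarithm of the right hand side of (\ref{part}) is eventually concave, with derivative $1/w+O(1/W)$. So $P_n(W-x)/P_n(W)\le Cz^x$ for all $x\ge0$, and this ratio is $(1+o(1))z^x$ for $x\le\beta$. Note also that $\Prob(a\ge a')=P_n(W-\wt a')/P_n(W)$. This gives the first two assertions, as well as
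$$\EE|a|_i\sim\sum_{j,k\ge1}z^{jk}\sim\beta .$$
The function $e^{|a|_i/2w}$ is a non-negative combination of indicator functions of events $a\ge a'$. Comparing with independent geometric variables, we get
$$\EE e^{|a|_i/2w}\le C\prod_{j\ge1}\frac{1-z^j}{1-z^{j-1/2}}\le Cw^{1/2},$$
where we used $(1-z^{j-1/2})^2\ge(1-z^j)(1-z^{j-1})$. Hence the $p$-th moment of $(|a|_i-\beta)^+$ is $O(w^p)$. The last two assertions follow.
\end{proof}

\subsection{Negatively twisted jet differentials}

Let $\mathcal J_W$ be the bundle on $X$ of logarithmic jet differentials of weight at most $W$. In a chart, a basis is given by the monomials $\prod(\partial^j\xi_i)^{a_{ij}}$ with $\wt a\le W$.

Choose a smooth projective modification $\pi:X'\to X$, isomorphic over $U_0$, on which $\langle dy_1\rangle\subset\langle dy_1,dy_2\rangle\subset\cdots$ extends to a flag of subbundles of $\pi^*\Omega$. Let $L_1,\dots,L_n$ be its successive quotients. Choose a very ample $A'$ such that $A'\otimes K_{X'}^{-1}$ is ample and all $A'\otimes L_i^{\pm1}$ are globally generated.

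Fix $0<\eta<1$ and an integer $j_0\geq1$, and put
$$M=\lfloor\eta\beta\rfloor,\qquad\mathcal L=A'^M\otimes\pi^*(\det\Omega)^{-\beta},\qquad\cV=H^0(X',\pi^*\mathcal J_W\otimes\mathcal L).$$
Refining the cover of $U$ while keeping $X'$, we may assume that $A'$ is trivial on $U_0$. Then $\cV\subset\mathcal O_W$. The \emph{low order} of a partial derivative in the coordinates $y_i^{(j)}$ is the number of differentiations with $0\le j\le j_0$.

\begin{proposition}\label{morse}
There are constants $c$ and $C_0$, independent of $\eta$ and $j_0$, such that the following hold for large $W$.

$(a)$ $\dim\cV\ge cM^nP_n(W)$.

$(b)$ Let $\Bbbk\supset\CC$ be a field and let $\mathfrak p$ be a prime ideal of $\Bbbk\otimes\mathcal O_W$. The elements of $\Bbbk\otimes\cV$ all of whose partial derivatives of low order at most $C_0M$ lie in $\mathfrak p$ form a subspace of dimension at most $\frac14\dim\cV$.
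\end{proposition}

\begin{proof}
Order the variables first by $j$ and then by $i$, and order the monomials lexicographically, starting from the largest variable. In frames adapted to the flag, the transition maps of $\pi^*\mathcal J_W$ are triangular for this order. So $\pi^*\mathcal J_W\otimes\mathcal L$ has a filtration with quotients
$$\mathcal L_a=A'^M\otimes\bigotimes_iL_i^{|a|_i-\beta},\qquad\wt a\le W.$$
Call $a$ \emph{typical} if $\sum_i||a|_i-\beta|\le M/2$ and $\sum_i\sum_{j\le j_0}a_{ij}\le M$. For typical $a$ we have $h^0(\mathcal L_a)\ge cM^n$, and $h^1(\mathcal L_a)=0$ by Kodaira vanishing. For every $a$, both numbers are at most $C(\beta+|a|)^n$. By Lemma \ref{prob} and the Cauchy--Schwarz inequality, the atypical exponents have proportion $o(1)$, and
$$\sum_{a\ \rm atypical}\big(h^0(\mathcal L_a)+h^1(\mathcal L_a)\big)=o(\beta^nP_n(W)).$$
Since $\dim\cV\ge\sum_a(h^0(\mathcal L_a)-h^1(\mathcal L_a))$, this proves (a).

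Suppose that $Q\in\Bbbk\otimes\cV$ has a typical leading exponent $a$. Its leading coefficient $Q_a$ is a nonzero section of $\mathcal L_a$. The multiplicity of $Q_a$ at any point is bounded by its $A'$-degree, which is at most $CM$. The partial derivative of $Q$ of multi-order $a$ is $a!\,Q_a$, and it has low order at most $M$. So some derivative of low order at most $(C+1)M$ is not in $\mathfrak p$. With $C_0=C+1$, every nonzero element of the subspace in (b) therefore has an atypical leading exponent. The dimension of this subspace is then at most $\sum_{a\ \rm atypical}h^0(\mathcal L_a)$.
\end{proof}

Cover the preimage in $X'$ of each chart by finitely many affine open sets $V$ which have \'etale coordinates and on which $A'$ is trivial. Let $\mathcal R_h$ be the space of regular functions on $V$ with poles of order at most $h$ along $X'\setminus V$. Its dimension is $O(h^n)$, and its elements have degree $O(h)$ in fixed generators of $\CC[V]$.

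\begin{lemma}\label{coef}
The coefficient of $\prod(\partial^j\xi_i)^{a_{ij}}$ in any $Q\in\cV$ lies in $\mathcal R_{C(\beta+|a|)}$.
\end{lemma}

\begin{proof}
Let $E$ be a component of $X'\setminus V$, and take a chart $\xi'$ at the image of its generic point. We have $\partial\xi_i'=\sum_kf_{ik}\partial\xi_k$ with rational functions $f_{ik}$, and $\partial f=\sum_k(v_kf)\partial\xi_k$ with fixed rational vector fields $v_k$. Each application of a $v_k$ raises the pole order along $E$ by a bounded amount and adds one factor to the monomial. So, in any monomial in the $\partial^j\xi_i'$, the coefficient of exponent $a$ has pole order at most $C|a|$. The change of frame of $\mathcal L$ contributes at most $C\beta$.
\end{proof}

\subsection{Reducing the poles}

Along an $S$-curve, an element of $\cV$ may have poles of order $W$ over $S$. We now show that very few linear conditions reduce this order to $M$.

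Suppose that at most $\kappa$ types are prescribed at each $\alpha\in S$. Let $\cQ$ be the space of $Q\in\cV[t]$, of degree at most $Ms$ in $t$, with the following property: for each $\alpha$, each prescribed type at $\alpha$ and each $V$ over its chart,
$$(t-\alpha)^MQ\in\CC[V][t][u_{ij}].$$

\begin{proposition}\label{interp}
If $W$ is large in terms of $\kappa$ and $\eta$, then for every $S$,
$$\dim\cQ\ge\tfrac34(Ms+1)\dim\cV .$$
\end{proposition}

\begin{proof}
Substitute (\ref{subst}) in $Q$. Each factor $T^{-1}$ lowers the weight by one. Let $\wt a=W-k$. The monomials which contribute to $u^a$ have at most $|a|+k$ factors. By Lemma \ref{coef}, the coefficient of $u^a$ lies in $T^{-k}\mathcal R_{C(\beta+|a|+k)}[T]$. It imposes no condition if $k\le M$, and at most $Ck(\beta+|a|+k)^n$ conditions otherwise.

By Lemma \ref{prob}, $\Prob(k>M)\le Cw^{-\eta}$, and $k$ and $|a|$ have $p$-th moments $O(\beta^p)$. By the Cauchy--Schwarz inequality, the total number of conditions is at most
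$$C\kappa s\,\beta^{n+1}w^{-\eta/2}P_n(W).$$
The number of unknowns is $(Ms+1)\dim\cV\ge csM^{n+1}P_n(W)$. The ratio tends to zero uniformly in $S$.
\end{proof}

\section{Equivariant maps of large degree}

The following is the main step of the paper.

\begin{theorem}\label{main}
Let $\epsilon>0$ and $\kappa\ge1$. Let $\Lambda$ be a set of $S$-curves of degree at least $\epsilon s$. Suppose that, for each $\alpha\in S$, at most $\kappa$ types occur among the members of $\Lambda$ at the points over $\alpha$. Then $\#\Lambda\le s^{C}$, where $C$ depends only on $g,m,\epsilon,\kappa$.
\end{theorem}

To prove the theorem, we suppose that there are counterexamples $(S_\nu,\Lambda_\nu)$ with $\#\Lambda_\nu>s_\nu^\nu$. We may assume that all their generic points lie in $U_0$. Note that $s_\nu\ge3$ by (\ref{slopes}).

\subsection{A differential ideal}

Fix a non-principal ultrafilter on the indices $\nu$; ``almost all'' refers to it. Let $\Bbbk$ be the subfield of the ultrapower of $\CC(t)$ formed by the sequences of rational functions of degree $O(s_\nu)$. It is a differential field. Put $\mathcal A=\bigcup_r\Bbbk\otimes\mathcal O_r$. We call a sequence of finite sets \emph{negligible} if, for some $C$, their cardinalities are at most $s_\nu^C$ for almost all $\nu$.

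By the Ritt--Raudenbush theorem \cite{Kol}, the radical differential ideals of $\mathcal A$ satisfy the ascending chain condition, and each is generated as such by finitely many elements. So each of them defines, for almost all $\nu$, a subset of $\Lambda_\nu$ consisting of solutions. Choose $I$ maximal among those whose solution sets are not negligible. Then
\begin{equation}\label{generic}
\text{for $f\notin I$, the solutions of $I$ on which $f$ vanishes are negligible.}
\end{equation}
In particular $I$ is prime.

Let $F$ be the fraction field of $\mathcal A/I$, let $F_j$ be the subfield generated by $\Bbbk\otimes\mathcal O_j$, and let $e_j$ be the transcendence degree of $F_j/F_{j-1}$. Choose a transcendence basis among the $y_i^{(j)}$ and differentiate the minimal equations of the others. This shows that $e_{j+1}\le e_j$, so $e_j=e$ for all $j\ge r$, say. It also gives a set $E$ of $e$ indices and relations
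\begin{equation}\label{solve}
\Delta y_i^{(r+1)}\equiv a_{i}+\sum_{k\in E}a_{ik}y_k^{(r+1)}\pmod I,\qquad1\le i\le n,
\end{equation}
where $\Delta,a_i,a_{ik}\in\Bbbk\otimes\mathcal O_r$ and $\Delta\notin I$. We clear denominators, so that their coefficients are polynomials in $t$. If $e=0$, then (\ref{generic}) and Proposition \ref{ode} show that the solutions of $I$ are negligible. Hence $e\ge1$.

Below, $W$ is fixed before $\nu$ varies. All the linear algebra then takes place in finitely many finite-dimensional $\Bbbk$-vector spaces, and so it holds over $\CC(t)$ for almost all $\nu$. We omit $\nu$ from the notation, and inequalities between complex dimensions are meant for almost all $\nu$.

\begin{lemma}\label{hilb}
Fix $C'$ and let $0\le x\le W$. Consider the polynomials of weight at most $x$ in the $y_i^{(j)}$, $j\ge1$, whose coefficients have degree at most $C'W$ in the generators of $\CC[U_0]$ and at most $Ws$ in $t$. Modulo $I$, they span a complex vector space of dimension at most
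$$sW^{C_1}z^{-x}\Phi^e,$$
where $C_1$ depends only on $I$ and $C'$.
\end{lemma}

\begin{proof}
Let $\mathcal P(h,x)$ be spanned by the products of a power $t^i$ with $i\le hs$, a monomial of degree at most $h$ in the generators of $\mathcal O_r$, and a monomial in the $y_k^{(j)}$ ($k\in E$, $j>r$) in which the numbers $j-r$ have sum at most $x$. By (\ref{solve}), $\Delta\partial$ maps $\mathcal P(h,x)$ into $\mathcal P(h+C,x+1)$ modulo $I$. By induction, $\Delta^{2j}y_i^{(j)}\in\mathcal P(Cj,j)+I$.

So multiplication by $\Delta^{2W}$, which is injective on $\mathcal A/I$, sends our space into the image of $\mathcal P(CW,x)$. The dimension of the latter is at most $sW^{C_1}P_e(x)$. Finally, $P_e(x)\le z^{-x}\Phi^e$.
\end{proof}

\subsection{Initial forms}

We shall choose $\eta$, then an even number $j_0=2h\ge r$, and then $W$. Let $\cQ$ be the space of Proposition \ref{interp} for the types occurring in $\Lambda$.

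Divide the coordinates of $J_WU_0$ into blocks. Block $0$ consists of the $y_i^{(j)}$ with $j\le j_0$, and for $j>j_0$, block $j$ consists of $y_1^{(j)},\dots,y_n^{(j)}$. A partial derivative then has a multi-order $\mu=(\mu_0,\mu_{j_0+1},\dots,\mu_W)$. We order these lexicographically, starting from $\mu_0$, and we put $\wt\mu=\sum_{j>j_0}j\mu_j$.

Let $\cQ^{\ge\mu}$ consist of the $Q\in\cQ$ whose derivatives of multi-order less than $\mu$ lie in $I$. For such $Q$, the derivatives of multi-order $\mu$ define a tensor $\mathrm{in}_\mu Q$ over $F$, symmetric in each block. Let $\cQ_\mu$ be the image of $\cQ^{\ge\mu}$ under $\mathrm{in}_\mu$.

A $\CC(t)$-subspace of $\CC(t)\otimes\cV$ of dimension $k$ meets $\cQ$ in dimension at most $k(Ms+1)$, as we see by projecting onto $k$ coordinates. So Propositions \ref{morse} and \ref{interp} give
\begin{equation}\label{lower}
\sum_{\mu_0\le C_0M,\ \wt\mu\le W}\dim\cQ_\mu\ \ge\ \tfrac12(Ms+1)\dim\cV\ \ge\ sP_n(W).
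\end{equation}

Let $\varrho_\mu$ be the dimension of the $F$-span of $\cQ_\mu$. Some $\varrho_\mu$ components of the tensors are injective on this span. Each component is a derivative of $Q$, and so it has weight at most $W-\wt\mu$. By Lemmas \ref{coef} and \ref{hilb},
\begin{equation}\label{upper}
\dim\cQ_\mu\le\varrho_\mu\,sW^{C_1}z^{\wt\mu-W}\Phi^e,
\end{equation}
with $C_1$ independent of $j_0$ and $\eta$.

For $j>j_0$, let $N_j$ be the space of linear forms on block $j$ which are annihilated by all derivations of $F/F_{j-1}$. Define $N_0$ in the same way, using the derivations of $F/\Bbbk$. Then
$$\dim N_j=n-e\quad(j>j_0),\qquad\dim N_0\le(n-e)j_0+n.$$

\begin{lemma}\label{conormal}
$\mathrm{in}_\mu Q\in\Sym^{\mu_0}N_0\otimes\bigotimes_{j>j_0}\Sym^{\mu_j}N_j$.
\end{lemma}

\begin{proof}
Let $j$ be a block with $\mu_j>0$, and let $v$ be one of the derivations defining $N_j$. Let $Q'$ be a derivative of $Q$ whose multi-order is obtained from $\mu$ by lowering $\mu_j$ by one. Then $Q'=0$ in $F$, so $v(Q')=0$. Expand this by the chain rule. The earlier blocks do not contribute, since $v$ kills them. The later blocks do not contribute, since they give derivatives of multi-order less than $\mu$. Thus the contraction of $\mathrm{in}_\mu Q$ with $v$ in block $j$ is zero.
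\end{proof}

\subsection{The rank of the initial forms}

By (\ref{slopes}) there is a constant $0<c_1<1$ with $\mu_{\min}(\varphi^*\Omega)\ge c_1\deg\varphi^*\Omega$ for every $S$-curve.

\begin{lemma}\label{rank}
Let $\eta$ be sufficiently small in terms of $\epsilon$. There are numbers $\theta_{ij}\ge0$, for $1\le i\le n-e$ and $j_0<j\le W$, with $\sum_i\theta_{ij}\le1-c_1$ for each $j$, such that the following holds for every $\mu$ in $(\ref{lower})$:
$$\varrho_\mu\le\dim\Sym^{\mu_0}N_0\cdot\#\Big\{(a_{ij}):\ \sum_ia_{ij}=\mu_j\text{ for all }j,\ \ \sum_{i,j}\theta_{ij}a_{ij}\ge(1-\tfrac{c_1}2)\beta\Big\}.$$
\end{lemma}

\begin{proof}
For each $\mu$, choose $\varrho_\mu$ elements of $\cQ^{\ge\mu}$ with independent initial forms. Choose also bases of the $N_j$. By (\ref{generic}), there is a solution $\varphi\in\Lambda$ of $I$ at which the finitely many denominators and minors involved are nonzero. We specialize to the jet of $\varphi$, which is a point of $J_WU_0$ over $\CC(Y)$. The ranks are preserved, and so is the conclusion of Lemma \ref{conormal}. Let $\varphi':Y\to X'$ be the lift of $\varphi$. Since $\varphi$ meets $U_0$, we have $\deg\varphi'^*A'\le Cd$.

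At each $P\in Y$ we use as coordinates the $u_{ij}$, together with \'etale coordinates on $X'$ at $\varphi'(P)$. For all but finitely many $P$ we take the $y_i^{(j)}$. The changes between these coordinate systems are block triangular: each block depends only on itself and on earlier blocks. So the lexicographically first term of the Taylor expansion of $Q$ transforms as a tensor under the diagonal blocks of the Jacobian.

As $P$ varies, the differentials of the coordinates in each block define a vector bundle on $Y$. For a block $j>j_0$, this bundle is $\varphi^*\Omega$ by (\ref{subst}). For block $0$, it is an iterated extension of $\varphi'^*\Omega^1_{X'}$ and $j_0$ copies of $\varphi^*\Omega$. Its slopes are at most $Cd$, with $C$ independent of $j_0$. We regard the $N_j$ as saturated subbundles of these bundles.

The coordinates are regular along $\varphi$ at $P$. By the definition of $\cQ$, all the Taylor coefficients of $Q$ have poles of order at most $M$ over $S$ and at most $Ms$ over $\infty$, and no other poles. So the initial forms are $\varrho_\mu$ generically independent global sections of
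$$\mathcal E_\mu=\Sym^{\mu_0}N_0\otimes\bigotimes_{j>j_0}\Sym^{\mu_j}N_j\otimes\varphi'^*\mathcal L\otimes t^*\mathcal O(2Ms).$$
Hence $\varrho_\mu$ is at most the rank of the part of $\mathcal E_\mu$ of non-negative slope in the Harder--Narasimhan filtration.

Put $k_\varphi=\deg\varphi^*\Omega$. Let $d_{ij}$, $1\le i\le n-e$, be the slopes of $N_j$, counted with multiplicity, and let $\theta_{ij}=\max(d_{ij},0)/k_\varphi$. Since $e\ge1$, the part of $N_j$ of positive slope is a proper subbundle of $\varphi^*\Omega$. Its degree is at most $k_\varphi-\mu_{\min}(\varphi^*\Omega)$, so $\sum_i\theta_{ij}\le1-c_1$.

In characteristic zero, slopes add under tensor products and symmetric powers. Each slope of $\mathcal E_\mu$ therefore corresponds to a monomial in block $0$ and an exponent $(a_{ij})$ with $\sum_ia_{ij}=\mu_j$, and it is at most
$$k_\varphi\Big(\sum\theta_{ij}a_{ij}-\beta\Big)+C\mu_0d+CMd+2Ms.$$
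We have $\mu_0\le C_0M$, $M\le\eta\beta$, $s\le d/\epsilon$ and $d\le Ck_\varphi$. So, for small $\eta$, the last three terms have sum at most $c_1\beta k_\varphi/2$. This proves the lemma.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}}.
Fix $\eta$ as in Lemma \ref{rank}. Let $\sum'$ denote the sum over all $(a_{ij})_{i\le n-e,\,j_0<j\le W}$ with $\sum\theta_{ij}a_{ij}\ge(1-c_1/2)\beta$. Recall that $j_0=2h$. On this set,
$$1\le w^{-h(1-c_1/2)}z^{-h\sum\theta_{ij}a_{ij}}.$$
Hence
$${\sum}'z^{\wt a}\le w^{-h(1-c_1/2)}\prod_{i,j}(1-z^{j-h\theta_{ij}})^{-1}.$$
The function $\theta\mapsto\log\frac{1-z^j}{1-z^{j-h\theta}}$ is convex on $[0,1]$ and vanishes at $0$. Therefore
$$\prod_{i,j}\frac{1-z^j}{1-z^{j-h\theta_{ij}}}\le\Big(\prod_{j>2h}\frac{1-z^j}{1-z^{j-h}}\Big)^{1-c_1}=\prod_{h<j\le2h}(1-z^j)^{-(1-c_1)}\le w^{h(1-c_1)}.$$
Since $\prod_{j>j_0}(1-z^j)^{-1}\le j_0!\,w^{-j_0}\Phi$, we get
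\begin{equation}\label{tail}
{\sum}'z^{\wt a}\le w^{-c_1h/2}\big(j_0!\,w^{-j_0}\Phi\big)^{n-e}.
\end{equation}
On the other hand,
\begin{equation}\label{lowblock}
\sum_{\mu_0\le C_0M}\dim\Sym^{\mu_0}N_0\le(C_0M+1)^{(n-e)j_0+n}=w^{(n-e)j_0+n+o(1)}.
\end{equation}
Combine (\ref{lower}), (\ref{upper}), Lemma \ref{rank}, (\ref{tail}) and (\ref{lowblock}). The powers $w^{(n-e)j_0}$ cancel, and we obtain
$$P_n(W)\le W^{C_1}\,w^{n-c_1h/2+o(1)}\,z^{-W}\Phi^n .$$
By (\ref{saddle}), this gives $1\le w^{C_2-c_1h/2+o(1)}$ as $W\to\infty$, where $C_2$ does not depend on $h$. Taking $h>2C_2/c_1$, we get a contradiction. \qed

\section{The number of families}

We now return to a curve $B$ of genus $q$ and a set $S\subset B$ of $s$ points. Let $t:B\to\PP^1$ have degree $m$. Let $S'$ be the union of $t(S)$ and the branch values of $t$. Then $s':=\#S'\le s+2q+2m$, and we may assume that $\infty\notin S'$.

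Take a family representing an element of $\mathcal F_g(B,S)$. The orderings of a fiber of $t$, together with level structures on the corresponding $m$ curves, form a $G$-torsor over $\PP^1\setminus S'$. It maps equivariantly to $U$. A connected component, compactified, is an $S'$-curve, since its $m$ components are pulled back from the given family by maps of the same degree. The map $\psi$ determines the germs of the moduli map at the points of a general fiber of $t$, up to order. So \emph{at most $m$ elements of $\mathcal F_g(B,S)$ give the same $S'$-curve.}

\begin{theorem}\label{subexp}
For every $\epsilon>0$, we have $\#\mathcal F_g(B,S)\le C(g,m,\epsilon)\,e^{\epsilon(q+s)}$.
\end{theorem}

\begin{proof}
Fix a large integer $k$. By Proposition \ref{small}, the number of $S'$-curves of degree less than $s'/k$ is at most $\exp(Cs'\log k/k)$.

Consider the other $S'$-curves. By (\ref{slopes}), $\sum c_\alpha\le Cs'$, so each of them has at most $Cs'/k$ points $\alpha$ with $c_\alpha>k$. Record these points and the types at all points above them. A record consists of a subset of $S'$ with at most $Cs'/k$ elements, at most $Cs'/k$ charts, and at most $Cs'/k$ non-negative integers $|G|\rho_i$ with sum at most $Cs'$. So there are at most $\exp(Cs'\log k/k)$ records.

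Among the curves with a given record, the number of types over each point of $S'$ is bounded in terms of $k$. By Theorem \ref{main}, there are at most $s'^{\,C(k)}$ such curves. Since $k$ is arbitrary, the theorem follows.
\end{proof}

\begin{theorem}\label{poly}
At most $(s+2)^{C(g,q,k)}$ elements of $\mathcal F_g(B,S)$ come from relatively minimal semistable fibrations whose singular fibers lie exactly over $S$ and have at most $k$ nodes each.
\end{theorem}

\begin{proof}
We can take $m\le q+1$. The divisor $D$ is bounded by the sum of the $m$ pull-backs of the boundary of the moduli stack of stable curves. The order of this boundary at a point of $B$ is the number of nodes in the fiber. So $c_\alpha\le mk$, and only boundedly many types occur.

Moreover, $c_\alpha\ge1/|G|$ for $\alpha\in t(S)$. By (\ref{slopes}) the degree is at least $cs$, and it is at least $1$. Hence it is at least $\epsilon s'$ for some $\epsilon=\epsilon(g,q)>0$, and Theorem \ref{main} applies.
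\end{proof}

\end{document}
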